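\documentclass[a4paper,12pt,leqno]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\mathfrak P}
\newcommand{\qq}{\mathfrak Q}
\newcommand{\mm}{\mathfrak m}
\newcommand{\MM}{\mathfrak M}
\newcommand{\cc}{\mathfrak c}
\newcommand{\LL}{\mathcal L}
\newcommand{\oo}{\mathcal O}
\newcommand{\gal}{\mathrm{Gal}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\pic}{\mathrm{Pic}}
\newcommand{\br}{\mathrm{Br}}
\newcommand{\sha}{\mathrm{Sha}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defn}[teo]{Definition}

\title{Period and index of torsors under abelian varieties over finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
The period of a torsor under an abelian variety is its order in the Weil--Ch\^atelet group, and its index is the least positive degree of a zero-cycle on it. Clark and Sharif proved that every elliptic curve over a number field has torsors of period $P$ and index $P^2$, for every $P$. In higher dimension the known constructions of torsors whose index exceeds the period need hypotheses on the abelian variety and on the ground field.

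We prove that every nonzero abelian variety over a number field has, for every $P>1$, infinitely many torsors of period $P$ whose index is divisible by $P^2$. For an abelian surface, and $P$ prime to an integer depending only on the surface, we obtain index exactly $P^2$. Over an infinite finitely generated field of Kronecker dimension $\delta$, and for $P$ prime to the characteristic, the exponent $2$ becomes $\min(\delta+1,2g)$, where $g$ is the dimension of the abelian variety. We also find arbitrarily many copies of $\Z/P\Z$ in Tate--Shafarevich groups over cyclic extensions of degree $P$.

The lower bounds come from reducing zero-cycles to finite fields, and use neither polarizations nor Brauer groups.

\section*{Introduction}

Let $A$ be an abelian variety of dimension $g\geq1$ over a field $K$ and let $X$ be a torsor under $A$. The \emph{period} of $X$ is the order of its class in $H^1(K,A)$. The \emph{index} $\ind(X)$ is the greatest common divisor of the degrees of the closed points of $X$. If the period $P$ is prime to the characteristic of $K$, then by Lang and Tate \cite{LangTate}
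\[P\mid\ind(X)\mid P^{2g}.\]
The period-index problem asks what else can be said. We study it for a given $A$ over a given finitely generated field.

\begin{defn}
The Kronecker dimension of a finitely generated field is its transcendence degree over the prime field in positive characteristic, and this degree plus one in characteristic zero.
\end{defn}

For elliptic curves over number fields the problem is solved. Cassels \cite{Cassels} found a curve of period $2$ and index $4$. Clark \cite{ClarkI} obtained period $p$ and index $p^2$, for a prime $p$, when the $p$-torsion is rational. Clark and Sharif \cite{ClarkSharif} obtained period $P$ and index $P^2$ for every elliptic curve and every $P$, and Sharif \cite{Sharif} obtained all the intermediate values.

Less is known in higher dimension. Clark \cite[Theorem 6]{ClarkII} constructed torsors of period $p$ and index larger than $p$, assuming that $A$ is strongly principally polarized and that the Galois action on $A[p]$ and on the N\'eron--Severi group is trivial. Creutz \cite{Creutz} developed this method further, again for principally polarized varieties. Larger indices occur for special varieties, such as products of curves with multiplicative reduction above $p$ over a large enough number field (see \cite{Gerritzen} and \cite[Theorem 1]{ClarkII}).

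Our main result, Theorem \ref{numberfields}, extends the lower bound of Clark and Sharif to all abelian varieties over all number fields. For every $P$ the group $H^1(K,A)$ contains an infinite direct sum of copies of $\Z/P\Z$ in which every element of order $Q$ has index divisible by $Q^2$, although all its local indices divide $Q$. We prove three further results.
\begin{enumerate}
\item Over a finitely generated field of Kronecker dimension $\delta\geq 1$ we reach indices divisible by $P^{\min(\delta+1,2g)}$ (Theorem \ref{fingen}). So the bound of Lang and Tate is attained for every $A$ as soon as $\delta\geq 2g-1$.
\item For an abelian surface over a number field we obtain index exactly $P^2$, if $P$ is prime to the self-intersection of some ample line bundle (Theorem \ref{surfaces}). For a principally polarized surface this covers every odd $P$.
\item For every abelian variety over a number field $K$ and every $n$, there are cyclic extensions $L/K$ of degree $P$ with $(\Z/P\Z)^n\subseteq\sha(A/L)$ (Theorem \ref{sha}). For prime $P$ this is a theorem of Ouyang and Xie \cite{OuyangXie}, preceded by \cite{ClarkII}, \cite{ClarkSharif} and \cite{Creutz}.
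\end{enumerate}

We do not determine the exact index of our torsors over number fields when $g\geq3$. We also leave open whether every positive integer is the index of a torsor under a given abelian variety, as is the case for elliptic curves \cite{ClarkLacy}.

The papers \cite{ClarkI}, \cite{ClarkII}, \cite{ClarkSharif} and \cite{Creutz} bound the index from below by a Brauer class attached to a theta group, which requires a polarization. Instead we add up the points of a zero-cycle and compare the sum with its reduction. The contribution of inertia to the index was already used in \cite{LangTate}; the new point is that Frobenius contributes one more factor $P$. Several devices are taken from \cite{ClarkI} and \cite{ClarkSharif}: primes at which the Mordell--Weil group becomes divisible, classes ramified at a pair of principal primes, and corestriction from a division field.

\section{Preliminary results}

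We denote by $K^s$ a separable closure of $K$ and by $G_L$ the group $\gal(K^s/L)$. Throughout, $P>1$ is an integer prime to the characteristic of $K$ and $\zeta\in K^s$ is a primitive $P$-th root of unity. Cocycles are continuous.

\subsection{Torsors and zero-cycles}

A cocycle $\xi:G_K\to A[P]$ defines a torsor $X_\xi$, whose class is the image of $\xi$ in $H^1(K,A)$. We identify $X_\xi(K^s)$ with the set $A(K^s)$, endowed with the action
\[\sigma*x=\sigma x+\xi(\sigma).\]
By a \emph{$\xi$-cycle} we mean a finite formal sum $z=\sum n_x[x]$, with $x\in A(K^s)$ and $n_x\in\Z$, which is invariant under this action. We set
\[\deg z=\sum n_x\in\Z,\qquad s(z)=\sum n_xx\in A(K^s).\]

\begin{prop}\label{indexcycles}
The degrees of the $\xi$-cycles are exactly the multiples of $\ind(X_\xi)$.
\end{prop}

\begin{proof}
The orbits of $G_K$ on $X_\xi(K^s)$ correspond to the closed points with separable residue field. In characteristic zero there is nothing more to prove. In general these points suffice to compute the index of a smooth variety, by Theorem 9.2 in \cite{GLL}.
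\end{proof}

\begin{lemma}\label{sum}
Let $\xi:G_K\to A[P]$ be a cocycle.
\begin{enumerate}
\item[(a)] If $\xi$ takes its values in $A[Q]$, with $Q\mid P$, then $\ind(X_\xi)$ divides $Q^{2g}$.
\item[(b)] If $z$ is a $\xi$-cycle and $\deg z$ kills all the values of $\xi$, then $s(z)\in A(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), the sum of the $[x]$ with $x\in A[Q]$ is a $\xi$-cycle. For (b), the invariance of $z$ gives $s(z)=\sigma s(z)+(\deg z)\xi(\sigma)$ for all $\sigma\in G_K$.
\end{proof}

The next two classical facts will be needed only for the upper bound in Theorem \ref{surfaces}.

\begin{prop}\label{picbr}
Let $X$ be a smooth projective geometrically integral variety over a field $K$ of characteristic zero. There is an exact sequence
\[\pic(X)\to\pic(X_{K^s})^{G_K}\to\br(K),\]
compatible with extensions of $K$. The second map is zero if $X(K)\neq\emptyset$.
\end{prop}

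\begin{proof}
This is part of the exact sequence of low degree terms of the Hochschild--Serre spectral sequence; see Section 5.4 in \cite{CTS}.
\end{proof}

\begin{prop}\label{descent}
Let $\LL$ be a line bundle on an abelian variety $A$ over an algebraically closed field of characteristic zero. The class of $\LL^{P}$ is invariant under translation by $A[P]$. There is an alternating pairing $e:A[P]\times A[P]\to\langle\zeta\rangle$ such that, whenever $e$ is trivial on a subgroup $U\subseteq A[P]$, the bundle $\LL^P$ is the pull-back of a line bundle on $A/U$.
\end{prop}

\begin{proof}
The first assertion follows from the theorem of the square. The pairing is the commutator pairing of the theta group of $\LL^P$; see Section 23 in \cite{Mumford}.
\end{proof}

\subsection{Valuations and Kummer characters}

Let $V$ be a valuation ring of $K^s$ in which $P$ is invertible, and assume that the residue field $k$ of $V\cap K$ is finite. The residue field of $V$ is an algebraic closure $\bar k$ of $k$. We denote by $D\subseteq G_K$ the decomposition group of $V$ and by $I$ its inertia group. We recall from \cite{EnglerPrestel} that $D/I\cong\gal(\bar k/k)$ and that the fixed field of $I$ has the same value group as $K$. A \emph{Frobenius element} is an element $\varphi\in D$ inducing $x\mapsto x^{\#k}$ on $\bar k$.

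Let $M\subseteq K^s$ be a finite extension of $K$ containing $\zeta$. For $f\in M^*$ we define $\chi_f:G_M\to\Z/P\Z$ by
\[\sigma(f^{1/P})=\zeta^{\chi_f(\sigma)}f^{1/P}.\]

\begin{lemma}\label{kummer}
Assume that $D\subseteq G_M$, so that $V\cap M$ has residue field $k$.
\begin{enumerate}
\item[(a)] If $f\in M^*$ is a unit of $V$, then $\chi_f(I)=0$, and $\zeta^{\chi_f(\varphi)}$ has the same residue as $f^{(\#k-1)/P}$. In particular $\chi_f(D)=0$ if the residue of $f$ is $1$.
\item[(b)] Let $f_0\in M^*$ be a unit of $V$ whose residue generates $k^*$. Assume that the value group of $M$ is free and that the values of $f_1,\dots,f_{r-1}\in M^*$ are part of a basis. Then $(\chi_{f_0},\dots,\chi_{f_{r-1}})$ maps $D$ onto $(\Z/P\Z)^r$ and $I$ onto $0\times(\Z/P\Z)^{r-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) the element $f^{1/P}$ is a unit of $V$. We reduce the equation defining $\chi_f$, recalling that the $P$-th roots of unity have distinct residues.

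In (b) we know from (a) that $\chi_{f_0}(I)=0$ and that $\chi_{f_0}(\varphi)$ generates $\Z/P\Z$. So it is enough to show that the other characters map $I$ onto $(\Z/P\Z)^{r-1}$. If they do not, there are integers $n_1,\dots,n_{r-1}$, not all divisible by $P$, such that $f=\prod f_j^{n_j}$ satisfies $\chi_f(I)=0$. Then $f^{1/P}$ is fixed by $I$, so the value of $f$ is divisible by $P$ in the value group of $M$. This contradicts the hypothesis.
\end{proof}

Now assume that $M/K$ is Galois and that $A[P]\subseteq A(M)$. For $f\in M^*$ and $a\in A[P]$ the homomorphism $\chi_f\,a$ is an element of $H^1(M,A[P])$. We denote by $[f,a]$ any cocycle of $G_K$ representing its corestriction.

\begin{lemma}\label{cores}
There are points $a_\gamma\in A[P]$, for $\gamma\in\gal(M/K)$, with $a_\gamma=a$ for $\gamma=1$, such that
\[[f,a](\sigma)=\sum_{\gamma}\chi_{\gamma f}(\sigma)\,a_\gamma\qquad\text{for all }\sigma\in G_M.\]
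If $K$ is a number field, $u$ is a place of $K$ and $f$ is a $P$-th power in every completion of $M$ above $u$, then the class of $[f,a]$ vanishes in $H^1(K_u,A[P])$.
\end{lemma}

\begin{proof}
Coboundaries vanish on $G_M$, so the restriction of $[f,a]$ to $G_M$ is the sum of the conjugates of $\chi_f\,a$. If $\gamma\zeta=\zeta^{c}$, the conjugate by $\gamma$ is $\chi_{\gamma f}\cdot c^{-1}\gamma a$. The last assertion holds because the localization of a corestriction is the sum of the local corestrictions.
\end{proof}

The following lemma is due to Lang and Tate \cite{LangTate}.

\begin{lemma}\label{local}
Let $F$ be a completion of a number field at a prime not dividing $P$, let $A$ have good reduction over $F$ and let $\xi:G_F\to A[Q]$ be a cocycle, with $Q\mid P$.
\begin{enumerate}
\item[(a)] If $\xi$ vanishes on inertia, then $X_\xi(F)\neq\emptyset$.
\item[(b)] If $Q$ divides the ramification index of a finite extension $F'/F$, then $X_\xi(F')\neq\emptyset$.
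\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the vanishing of the unramified cohomology of $A$ (Proposition I.3.8 in \cite{Milne}). On inertia $\xi$ is a homomorphism, which factors through the procyclic tame quotient. In this quotient the inertia group of $F'$ consists of $Q$-th powers, so (b) follows from (a).
\end{proof}

\subsection{Primes and class field theory}

\begin{teo}\label{chebotarev}
Let $R$ be a normal domain of positive dimension, finitely generated as a ring. Let $M$ be a finite Galois extension of its field of fractions, such that the integral closure of $R$ in $M$ is \'etale over $R$. Then infinitely many maximal ideals of $R$ split completely in $M$.
\end{teo}

\begin{proof}
This is a case of the Chebotarev theorem for schemes of finite type over $\Z$; see \cite{Serre}.
\end{proof}

\begin{teo}\label{cft}
Let $K$ be a number field.
\begin{enumerate}
\item[(a)] Every ray class of $K$ contains infinitely many primes of absolute degree $1$.
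\item[(b)] An element of $\br(K)$ which is trivial at all places, with at most one exception, is trivial.
\item[(c)] Let $T$ be a finite nonempty set of primes not dividing $P$, and for each $u\in T$ let a cyclic extension of $K_u$ of degree $P$ be given. Then some cyclic extension of $K$ of degree $P$ has these completions.
\end{enumerate}
\end{teo}

\begin{proof}
Part (a) is the Chebotarev theorem for a ray class field. Part (b) follows from the Hasse principle and the reciprocity law for $\br(K)$. Part (c) is the Grunwald--Wang theorem (Chapter X of \cite{ArtinTate}). Its special case imposes a condition only for even $P$ and only at primes above $2$, which are then excluded from $T$.
\end{proof}

\section{Main results}

From now on $K$ is an infinite finitely generated field, of Kronecker dimension $\delta\geq1$. We put $N=P^{2g+1}$. Let $M_0$ be the field generated over $K$ by $\zeta$ and by all the points $x\in A(K^s)$ with $Nx\in A(K)$. The group $A(K)$ is finitely generated \cite{LangNeron}, so $M_0/K$ is a finite Galois extension. Note that $A[N]\subseteq A(M_0)$.

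\subsection{Admissible valuations}

\begin{defn}
A valuation ring $V$ of $K^s$ is admissible if:
\begin{enumerate}
\item $P$ is invertible in $V$ and the residue field $k$ of $V\cap K$ is finite;
\item $A$ extends to an abelian scheme over $V\cap K$;
\item the decomposition group $D$ of $V$ is contained in $G_{M_0}$.
\end{enumerate}
\end{defn}

Let $V$ be admissible and let $\bar A$ be the special fibre of the abelian scheme. By the valuative criterion of properness there is a $D$-equivariant reduction homomorphism
\[\rho:A(K^s)\to\bar A(\bar k).\]
It is bijective on $N$-torsion, and we use it to identify $A[N]$ with $\bar A[N]$. Since $D$ acts trivially on $A[P]$, every cocycle $\xi:G_K\to A[P]$ is a homomorphism on $D$. The group $\xi(D)/\xi(I)$ is cyclic, generated by $\xi(\varphi)$ for any Frobenius element $\varphi$.

\begin{lemma}\label{fixed}
Let $V$ be admissible, let $n\mid P^{2g}$ and let $y\in\bar A(\bar k)$. If
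\[ny\in\rho(A(K))+A[P],\]
then $y$ is fixed by $D$.
\end{lemma}

\begin{proof}
Write $ny=\rho(t+c)$, with $t\in A(K)$ and $c\in A[P]$, and choose $x\in A(K^s)$ with $nx=t+c$. Since $P$ divides $N/n$, we have $Nx=(N/n)t\in A(K)$. So $x\in A(M_0)$, and $\rho(x)$ is fixed by $D$. The point $y-\rho(x)$ is killed by $n$, hence it lies in $A[N]$ and is also fixed by $D$.
\end{proof}

\subsection{A lower bound for the index}

All our lower bounds rest on the next lemma. Part (a) is local. Part (b) is global, since it uses that $s(z)$ lies in $A(K)$.

\begin{lemma}\label{key}
Let $V$ be admissible, let $\xi:G_K\to A[P]$ be a cocycle and let $z$ be a $\xi$-cycle.
\begin{enumerate}
\item[(a)] The order of $\xi(I)$ divides $\deg z$.
\item[(b)] If $\deg z$ kills all the values of $\xi$, then the order of $\xi(D)$ divides $\deg z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W=\xi(I)$ and $n=\#W$, so that $n\mid P^{2g}$. We let $D$ act on $\bar A(\bar k)$ by $\sigma*x=\sigma x+\xi(\sigma)$. The map $\rho$ is equivariant for the twisted actions. Hence the formal sum $\bar z$, obtained by reducing each point of $z$, is invariant under $D$.

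The group $I$ acts through the translations by $W$, so the multiplicities of $\bar z$ are constant on the cosets of $W$. We can therefore write
\[\bar z=\sum_{j}n_j\sum_{w\in W}[x_j+w],\]
where the $x_j$ lie in distinct cosets and the $n_j$ are nonzero. Put
\[m=\sum_j n_j,\qquad y=\sum_j n_jx_j.\]
Then $\deg z=nm$, which proves (a). Moreover
\[\rho(s(z))=ny+m\sum_{w\in W}w.\]
Under the hypothesis of (b) we have $s(z)\in A(K)$, by Lemma \ref{sum}. So $y$ is fixed by $D$, by Lemma \ref{fixed}.

Let $\varphi$ be a Frobenius element and let $b=\xi(\varphi)$. Since $\varphi$ fixes $W$, its twisted action sends the coset $x_j+W$ to $\varphi x_j+b+W$. By the invariance of $\bar z$, it permutes the cosets $x_j+W$ and preserves their multiplicities. Thus
\[\varphi y+mb=\sum_j n_j(\varphi x_j+b)\equiv\sum_j n_jx_j=y\pmod W.\]
Since $\varphi y=y$, we get $mb\in W$. Now $b$ generates $\xi(D)/W$, so the order of this group divides $m$, and $\#\xi(D)$ divides $nm$.
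\end{proof}

The next definition describes the cocycles that we have to construct.

\begin{defn}
A diagonal system of rank $r$ is an infinite sequence of cocycles $\xi_i:G_K\to A[P]$ and of admissible valuation rings $V_i$, with decomposition groups $D_i$ and inertia groups $I_i$, such that:
\begin{enumerate}
\item $\xi_i(D_i)\cong(\Z/P\Z)^r$ and $\xi_i(I_i)\cong(\Z/P\Z)^{r-1}$ for all $i$;
\item $\xi_j(D_i)=0$ for all $j\neq i$.
\end{enumerate}
\end{defn}

\begin{prop}\label{diagonal}
Let $(\xi_i,V_i)$ be a diagonal system of rank $r\geq2$. Then the homomorphism
\[\bigoplus_{i\geq1}\Z/P\Z\to H^1(K,A),\]
which sends $c=(c_i)$ to the class of $\xi=\sum c_i\xi_i$, is injective. If $c$ has order $Q$, then $X_\xi$ has period $Q$ and
\[Q^r\mid\ind(X_\xi)\mid Q^{2g}.\]
\end{prop}

\begin{proof}
Let $Q_i$ be the order of $c_i$, so that $Q$ is the least common multiple of the $Q_i$. The cocycle $\xi$ takes its values in $A[Q]$, and Lemma \ref{sum} gives the upper bound.

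On $D_i$ we have $\xi=c_i\xi_i$. Hence $\#\xi(D_i)=Q_i^r$ and $\#\xi(I_i)=Q_i^{r-1}$. By Proposition \ref{indexcycles} there is a $\xi$-cycle $z$ of degree $\ind(X_\xi)$. Since $r\geq2$, Lemma \ref{key}(a) shows that every $Q_i$ divides $\deg z$, and therefore so does $Q$. Thus Lemma \ref{key}(b) applies: every $Q_i^r$ divides $\deg z$, and therefore so does $Q^r$.

In particular $X_\xi$ has no rational point if $c\neq0$. So the homomorphism is injective, and the period of $X_\xi$ is $Q$.
\end{proof}

\subsection{Torsors over finitely generated fields}

\begin{prop}\label{existence}
There exists a diagonal system of rank $r=\min(\delta+1,2g)$.
\end{prop}

\begin{proof}
We choose a finitely generated subring $R\subseteq K$ with field of fractions $K$. After inverting a nonzero element we may assume that $R$ is regular, that $P$ is invertible in $R$, that $A$ extends to an abelian scheme over $R$ and that the integral closure $R'$ of $R$ in $M_0$ is \'etale over $R$. The local rings of $R'$ at its maximal ideals are then regular of dimension $\delta$, with finite residue fields. We also fix points $a_0,\dots,a_{r-1}$ which are part of a basis of $A[P]$.

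We construct $\xi_i$ and $V_i$ by induction, in such a way that $V_i$ dominates the local ring of $R$ at a maximal ideal $\mm_i$. Suppose that this has been done for all indices $h<i$. Let $M_i\supseteq M_0$ be a finite Galois extension of $K$ such that all the $\xi_h$ vanish on $G_{M_i}$. We apply Theorem \ref{chebotarev} to a localization of $R$ over which $M_i$ is \'etale. This gives a maximal ideal $\mm_i$ of $R$, different from the $\mm_h$, which splits completely in $M_i$. Let $\MM$ be a maximal ideal of $R'$ above $\mm_i$.

By the Chinese remainder theorem there are $f_0,\dots,f_\delta\in R'$ such that:
\begin{enumerate}
\item the residue of $f_0$ generates $(R'/\MM)^*$;
\item $f_1,\dots,f_\delta$ lie in $\MM$ and give a basis of $\MM/\MM^2$;
\item every $f_j$ is congruent to $1$ modulo each maximal ideal of $R'$, other than $\MM$, which lies above one of $\mm_1,\dots,\mm_i$.
\end{enumerate}
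The chain of primes $(f_1)\subset(f_1,f_2)\subset\dots$ of the regular local ring $R'_\MM$ defines, by composition of discrete valuations, a valuation of $M_0$ dominating $R'_\MM$. Its residue field is $R'/\MM$, and the values of $f_1,\dots,f_\delta$ form a basis of its value group. Let $V_i$ be the ring of an extension of this valuation to $K^s$.

The image of $D_i$ in $\gal(M_i/K)$ stabilizes a maximal ideal above $\mm_i$, namely the centre of $V_i$. Since $\mm_i$ splits completely, we get $D_i\subseteq G_{M_i}$. So $V_i$ is admissible, and $\xi_h(D_i)=0$ for $h<i$.

Taking corestrictions from $M_0$, we define
\[\xi_i=\sum_{j=0}^{r-1}[f_j,a_j].\]
For $h<i$ all the conjugates $\gamma f_j$ have residue $1$ in $V_h$. So $\xi_i(D_h)=0$, by Lemma \ref{cores} and Lemma \ref{kummer}(a). The conjugates $\gamma f_j$ with $\gamma\neq1$ also have residue $1$ in $V_i$, because $\gamma^{-1}\MM\neq\MM$. Hence on $D_i$ we have
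\[\xi_i=\sum_{j=0}^{r-1}\chi_{f_j}\,a_j.\]
By Lemma \ref{kummer}(b), $\xi_i(D_i)=\langle a_0,\dots,a_{r-1}\rangle$ and $\xi_i(I_i)=\langle a_1,\dots,a_{r-1}\rangle$.
\end{proof}

\begin{teo}\label{fingen}
Let $A$ be an abelian variety of dimension $g\geq1$ over a finitely generated field $K$ of Kronecker dimension $\delta\geq1$, and let $P$ be prime to the characteristic of $K$. Then $H^1(K,A)$ has a subgroup isomorphic to $\bigoplus_{i\geq1}\Z/P\Z$ in which every element of order $Q$ has index divisible by $Q^{\min(\delta+1,2g)}$. If $\delta\geq2g-1$, this index is exactly $Q^{2g}$.
\end{teo}

\begin{proof}
Since $\min(\delta+1,2g)\geq2$, this follows from Proposition \ref{existence} and Proposition \ref{diagonal}.
\end{proof}

\subsection{Torsors over number fields}

In this subsection $K$ is a number field. Class field theory allows us to control the cocycles at all places.

\begin{lemma}\label{twoprimes}
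Let $a,b\in A[P]$, let $M\supseteq M_0$ be a finite Galois extension of $K$ and let $S$ be a finite set of places of $K$. Then there exist two distinct primes $v,w\notin S$, a valuation ring $V$ of $K^s$ above $v$ and a cocycle $\xi:G_K\to A[P]$ such that:
\begin{enumerate}
\item[(a)] $v$ and $w$ split completely in $M$, do not divide $P$ and are primes of good reduction for $A$; in particular $V$ is admissible;
\item[(b)] $\xi(I)=\langle a\rangle$ and $\xi(D)=\langle a,b\rangle$;
\item[(c)] the class of $\xi$ vanishes in $H^1(K_u,A[P])$ for all $u\in S$;
\item[(d)] $X_\xi(K_u)\neq\emptyset$ for all places $u\neq v,w$.
\end{enumerate}
\end{lemma}

\begin{proof}
We enlarge $S$ so that it contains the infinite places, the primes dividing $P$, the primes of bad reduction and the primes ramified in $M$. Let $\cc$ be a modulus of $M$, divisible exactly by the places above $S$, such that every $f\equiv1\pmod\cc$ is a $P$-th power at these places. All corestrictions are taken from $M$.

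By Theorem \ref{cft}(a) there is a principal prime $\pp=(f_1)$ of $M$, of absolute degree $1$, with $f_1\equiv1\pmod\cc$. The prime $v$ below it is not in $S$ and splits completely in $M$. Let $V$ lie above $\pp$ and let $\varphi\in D$ be a Frobenius element. For $\gamma\neq1$ the element $\gamma f_1$ is a unit at $\pp$. So, by Lemma \ref{cores} and Lemma \ref{kummer}, the cocycle $[f_1,a]$ maps $I$ onto $\langle a\rangle$. We do not know its value at $\varphi$, and we correct it by means of a second prime. Put
\[b'=b-[f_1,a](\varphi).\]

We choose $f\in\oo_M$ such that
\[f\equiv1\pmod{\cc\textstyle\prod_{\gamma\neq1}\gamma\pp},\qquad f^{(q-1)/P}\equiv\zeta\pmod\pp,\]
where $q=\#\oo_M/\pp$. By Theorem \ref{cft}(a), the ray class of $(f)$ modulo $\cc\prod_\gamma\gamma\pp$ contains a prime $\qq$ of absolute degree $1$. It has a generator $f_0$ satisfying the same congruences as $f$. The prime $w$ below $\qq$ is not in $S\cup\{v\}$ and splits completely in $M$. This gives (a). We define
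\[\xi=[f_1,a]+[f_0,b'].\]
By Lemma \ref{cores} and Lemma \ref{kummer}(a), the second term equals $\chi_{f_0}b'$ on $D$; it vanishes on $I$ and has value $b'$ at $\varphi$. So $\xi(I)=\langle a\rangle$ and $\xi(\varphi)=b$, which gives (b).

Property (c) follows from the last assertion of Lemma \ref{cores}, and it implies (d) for $u\in S$. If $u\notin S\cup\{v,w\}$, the inertia groups above $u$ are contained in $G_M$, and all the conjugates of $f_0$ and $f_1$ are units above $u$. By Lemma \ref{cores} the cocycle $\xi$ vanishes on these inertia groups, so $X_\xi(K_u)\neq\emptyset$ by Lemma \ref{local}(a).
\end{proof}

\begin{prop}\label{sequence}
Let $a,b\in A[P]$ generate a subgroup isomorphic to $(\Z/P\Z)^2$ and let $M\supseteq M_0$ be a finite Galois extension of $K$. Then there are a diagonal system $(\xi_i,V_i)$ of rank $2$ and distinct primes $v_1,w_1,v_2,w_2,\dots$, with $V_i$ above $v_i$, such that each $(v_i,w_i,V_i,\xi_i)$ has properties (a), (b) and (d) of Lemma \ref{twoprimes}.
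\end{prop}

\begin{proof}
We apply Lemma \ref{twoprimes} repeatedly. At step $i$ we take $S=\{v_h,w_h:h<i\}$, and we replace $M$ by a finite Galois extension $M_i\supseteq M$ of $K$ such that the $\xi_h$ with $h<i$ vanish on $G_{M_i}$. Then $\xi_h(D_i)=0$, by property (a). By property (c) the restriction of $\xi_i$ to $D_h$ is a coboundary. It is therefore zero, because $D_h$ acts trivially on $A[P]$.
\end{proof}

We can now state our main result.

\begin{teo}\label{numberfields}
Let $A$ be a nonzero abelian variety over a number field $K$ and let $P>1$ be an integer. There is an infinite sequence $X_1,X_2,\dots$ of torsors under $A$ with the following properties.
\begin{enumerate}
\item Each $X_i$ has period $P$ and index divisible by $P^2$, and has points over all the completions of $K$ with at most two exceptions.
\item The classes of the $X_i$ form a basis of a free $\Z/P\Z$-submodule of $H^1(K,A)$.
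\item Every element of order $Q$ of this submodule has index divisible by $Q^2$ over $K$, and index dividing $Q$ over every completion of $K$.
\end{enumerate}
\end{teo}

\begin{proof}
We take $X_i=X_{\xi_i}$, with the $\xi_i$ of Proposition \ref{sequence}. By that proposition and Proposition \ref{diagonal}, only the assertion on the local indices remains to be proved. An element of order $Q$ is represented by a cocycle $\xi=\sum c_i\xi_i$ with values in $A[Q]$. It is locally trivial outside the primes $v_i$ and $w_i$. At these primes it is split by a totally ramified extension of degree $Q$, by Lemma \ref{local}(b).
\end{proof}

For $g=1$ the points $a$ and $b$ necessarily have a nontrivial Weil pairing. For $g\geq2$ we are free to choose them orthogonal. Then the Brauer class used in \cite{ClarkII} vanishes, and this gives an upper bound as in that paper, while our lower bound still holds.

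\begin{teo}\label{surfaces}
Let $A$ be an abelian variety of dimension $g\geq2$ over a number field $K$, let $\LL$ be an ample line bundle on $A$ and let $P>1$ be prime to the self-intersection number $(\LL^g)$. Then there are infinitely many torsors $X$ under $A$ of period $P$ with
\[P^2\mid\ind(X)\mid P^g.\]
In particular, if $A$ is a surface, these torsors have index exactly $P^2$.
\end{teo}

\begin{proof}
Let $e$ be the pairing of Proposition \ref{descent} and let $a,a',a''$ be part of a basis of $A[P]$. Write $e(a,a')=\zeta^{n'}$ and $e(a,a'')=\zeta^{n''}$, choose coprime integers $m',m''$ with $m'n'+m''n''=0$, and put $b=m'a'+m''a''$. Then $U=\langle a,b\rangle$ is isomorphic to $(\Z/P\Z)^2$, and $e$ is trivial on $U$.

Let $\pi:A\to A/U$ be the quotient map, defined over $M_0$. By Proposition \ref{descent} there are a finite Galois extension $M\supseteq M_0$ of $K$ and a line bundle $\LL'$ on $(A/U)_M$ with $\pi^*\LL'\cong\LL^P$. We apply Proposition \ref{sequence} to $a$, $b$ and $M$, and we put $X=X_{\xi_i}$ for any $i$. By Proposition \ref{diagonal} these torsors are distinct, have period $P$ and satisfy $P^2\mid\ind(X)\mid P^{2g}$.

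Over $K^s$ the varieties $X$ and $A$ coincide, and the two Galois actions differ by translations by points of $A[P]$. Hence the class of $\LL^P$ lies in $\pic(X_{K^s})^{G_K}$. Let $\beta\in\br(K)$ be its image under the map of Proposition \ref{picbr}.

For $u\neq v_i,w_i$ we have $X(K_u)\neq\emptyset$, so $\beta$ is trivial at $u$. The ring $V_i$ gives an embedding of $M$ into $K_{v_i}$. Since $\xi_i(D_i)=U$, we have $\pi(\sigma*x)=\sigma\pi(x)$ for $\sigma\in D_i$. So $\pi$ defines a morphism $X\to A/U$ over $K_{v_i}$. The pull-back of $\LL'$ is a line bundle on $X_{K_{v_i}}$ with geometric class $\LL^P$, and hence $\beta$ is trivial at $v_i$ too. By Theorem \ref{cft}(b) we conclude that $\beta=0$.

Thus $\LL^P$ comes from a line bundle on $X$. Its $g$-fold self-intersection is the class of a zero-cycle of degree $P^g(\LL^g)$. So $\ind(X)$ divides
\[\gcd\left(P^g(\LL^g),P^{2g}\right)=P^g.\qedhere\]
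\end{proof}

If a surface has a principal polarization $\lambda$ over $K$, then $2\lambda$ comes from a line bundle over $K$, whose self-intersection is $8$. So in this case Theorem \ref{surfaces} applies to every odd $P$, and every odd square is the index of a torsor under $A$.

We end with the application to Tate--Shafarevich groups.

\begin{teo}\label{sha}
Let $A$ be a nonzero abelian variety over a number field $K$, and let $P>1$ and $n\geq1$ be integers. There is a set $T$ of $2n$ primes of $K$ such that $\sha(A/L)$ contains a subgroup isomorphic to $(\Z/P\Z)^n$, for every extension $L/K$ of degree $P$ which is totally ramified at all the primes of $T$. Infinitely many of these extensions are cyclic.
\end{teo}

\begin{proof}
With the notation of Proposition \ref{sequence}, let $T=\{v_1,w_1,\dots,v_n,w_n\}$. Let $L\subseteq K^s$ be as in the statement and let $\xi=\sum_{i=1}^nc_i\xi_i$. The torsor $X_\xi$ has points over the completions of $L$ at the places not above $T$. By Lemma \ref{local}(b) it also has points at the places above $T$. So it defines an element of $\sha(A/L)$, and it remains to show that $X_\xi(L)\neq\emptyset$ implies $c_1=\dots=c_n=0$.

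Let $x\in A(K^s)$ be fixed by the twisted action of $G_L$. Then
\[z=\sum_{\sigma\in G_K/G_L}[\sigma*x]\]
is a $\xi$-cycle of degree $P$, so $s(z)\in A(K)$ by Lemma \ref{sum}. We fix $i\leq n$ and we denote by $\rho$ the reduction map of $V_i$. Since $v_i$ is totally ramified in $L$, we have $G_K=I_iG_L$. So the representatives $\sigma$ can be chosen in $I_i$, and then $\rho(\sigma*x)=\rho(x)+\xi(\sigma)$. It follows that
\[P\rho(x)\in\rho(s(z))+A[P].\]
By Lemma \ref{fixed} the point $\rho(x)$ is fixed by $D_i$.

For $\sigma\in D_i\cap G_L$ we have $\sigma x+\xi(\sigma)=x$, and reducing this equation gives $\xi(\sigma)=0$. Since $D_i=I_i(D_i\cap G_L)$, we obtain $\xi(D_i)=\xi(I_i)$. If $Q_i$ is the order of $c_i$, these two groups have orders $Q_i^2$ and $Q_i$. Hence $c_i=0$.

Finally, if a prime $u\nmid P$ splits completely in $K(\zeta)$, then adjoining a $P$-th root of a uniformizer gives a totally ramified cyclic extension of $K_u$ of degree $P$. This applies to the primes of $T$, so Theorem \ref{cft}(c) provides a cyclic $L$. By prescribing ramification at further primes of this kind we obtain infinitely many.
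\end{proof}

\end{document}
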